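\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
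\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\PC}{PC}
\DeclareMathOperator{\Bas}{Bas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Exponential growth of multipliers]{Nonzero multipliers of post-critically finite endomorphisms grow exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Le proved that a nonzero multiplier of a post-critically finite endomorphism of $\PP^N$ has modulus greater than one. We show that the modulus is at least $\kappa^n$, where $n$ is the period and $\kappa>1$ depends only on $N$ and on the degrees of the map and of its post-critical set. Moreover, the finite Lyapunov exponents of all invariant measures have a common positive lower bound. Bounds of both kinds hold on Zariski tangent spaces for int-amplified endomorphisms of normal projective varieties with a branch boundary, so no polarization is required. They come from a form of subhyperbolicity: the locus of unbounded ramification is superattracting, and away from it pull-backs shrink exponentially. We also decompose the non-wandering set into the small Julia sets of finitely many periodic subvarieties.
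\end{abstract}

\maketitle

\section{Introduction}

Consider an endomorphism $f$ of $\PP^N$ of algebraic degree $d\geq2$, with critical set $C(f)$. It is called \emph{post-critically finite} (PCF) when $\PC(f):=\bigcup_{n\geq1}f^n(C(f))$ is algebraic; this set is then a hypersurface. The \emph{multipliers} of a cycle of period $n$ are the eigenvalues of $Df^n$ at any of its points.

In dimension one, a PCF map expands an orbifold metric near its Julia set \cite[Theorem~19.6]{Mil06}, so its nonzero multipliers grow exponentially with the period. In arbitrary dimension, Le \cite{Le26} recently proved that each nonzero multiplier has modulus greater than one. His theorem treats one cycle at a time. It allows the multipliers of long cycles to approach the unit circle, and it does not concern nonperiodic orbits. We prove the uniform statement.

\begin{mainthm}
Let $f$ be a PCF endomorphism of $\PP^N$ of degree $d\geq2$.
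\begin{enumerate}
\item There is $\kappa>1$, depending only on $N$, $d$ and $\deg\PC(f)$, such that whenever $f^n(p)=p$, every eigenvalue of $D_pf^n$ is zero or has modulus at least $\kappa^n$.
\item There is $\chi>0$, depending only on $f$, such that the Lyapunov exponents of every ergodic $f$-invariant probability measure lie in $\{-\infty\}\cup[\chi,\infty)$.
\end{enumerate}
\end{mainthm}

The dependence on $\deg\PC(f)$ cannot be removed (Example~\ref{ex:degree}). The bound in~(1) passes to all Galois conjugates of a multiplier (Corollary~\ref{cor:height}).

Before \cite{Le26}, the inequality $|\lambda|>1$ was known for $N=2$ and for cycles outside $\PC(f)$ \cite{Le22}; see also Astorg \cite{Ast20}. Sun and Zhao \cite{SZ26} attached to each periodic point a periodic subvariety, its algebraic core, which carries the nonzero multipliers. They showed that these subvarieties are finite in number and transversally superattracting, and that the Fatou set consists of superattracting basins. For $N=2$, Ji \cite{Ji} described the Julia sets and proved expansion on invariant compact sets without critical points; see also his appendix to \cite{SZ26}, and Maegawa \cite{Mae08} on Axiom~A. Ueda \cite{Ued11} studied strictly critically finite maps in all dimensions. We know of no earlier uniform bound for a general PCF map when $N\geq2$. The difficulty is that repelling cycles may accumulate on the critical set.

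\subsection*{The setting}
An endomorphism $g$ of a normal projective variety $X$ is \emph{int-amplified} \cite{Men20} if $g^*H\otimes H^{-1}$ is ample for some ample line bundle $H$. Such a map is finite and surjective. Polarized endomorphisms are int-amplified, but not conversely (Example~\ref{ex:amplified}). Following \cite{Le26}, we say that $g$ \emph{admits a branch boundary} if there is a closed algebraic set $B\subsetneq X$, containing $\Sing X$, such that all iterates of $g$ are unramified over $X\setminus B$. Le also asks that $g(B)\subset B$. This defines the same class of maps \cite[Lemma~2.6]{Le26}, and we shall not need it. A PCF endomorphism of $\PP^N$ has both properties, with $B=\PC(f)$.

Distances and norms are induced by a Fubini--Study metric. A closed algebraic set $A\subset X$ is \emph{superattracting} if $g(A)\subset A$ and there are $n\geq1$ and $C>0$ with
\[
\dist(g^n(x),A)\leq C\dist(x,A)^2\qquad(x\in X).
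\]
Its \emph{basin} $\Bas(A):=\{x:\dist(g^j(x),A)\to0\}$ is then open and totally invariant, and the convergence is locally uniform on it. The empty set counts as superattracting, with empty basin.

\subsection*{Subhyperbolicity}
Write $\deg_xg^n$ for the local degree of $g^n$ at $x$. The \emph{locus of unbounded ramification} is
\[
E(g):=\bigl\{y\in X:\ \sup\{\deg_xg^n:n\geq0,\ g^n(x)=y\}=\infty\bigr\}.
\]
For a PCF rational map, it is the union of the superattracting cycles.

\begin{thmA}
Let $g$ be an int-amplified endomorphism of a normal projective variety $X$ which admits a branch boundary, and let $E:=E(g)$.
\begin{enumerate}
\item The set $E$ is a proper closed algebraic subset of $X$, and it is superattracting.
\item There is $\kappa_0>1$ with the following property. For every $y\in X\setminus E$ there are an open neighbourhood $U$ of $y$ and $C>0$ such that, for all $n$, every connected component of $g^{-n}(U)$ has diameter at most $C\kappa_0^{-n}$.
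\item The compact set $J(g):=X\setminus\Bas(E)$ is nonempty. It is the closure of the set of periodic points outside $E$, and it is the Hausdorff limit of $g^{-n}(y)$ for every $y\notin E$. If $X=\PP^N$, it is the support of the equilibrium measure.
\end{enumerate}
\end{thmA}

\subsection*{Cores and exponents}
Extending the terminology of \cite{SZ26}, we call \emph{core} any irreducible subvariety $Z\subset X$ which is superattracting for an iterate of $g$. The variety $X$ itself is a core. The iterate induces a map $g_Z$ on the normalization $\nu\colon W\to Z$, and Theorem~A applies to $g_Z$ (Proposition~\ref{prop:normalization}). The set $\Lambda_Z:=\nu(J(g_Z))$ does not depend on the iterate. If $Z$ is a point, then $\Lambda_Z=Z$.

\begin{thmB}
Let $g$ be as in Theorem~A. There are finitely many cores, and the sets $\Lambda_Z$ are pairwise disjoint. If $g^r$ maps each core to itself, then every orbit of $g^r$ has its limit set in one $\Lambda_Z$. The non-wandering set of $g$ and the closure of its periodic points are both equal to $\bigcup_Z\Lambda_Z$.
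\end{thmB}

For PCF maps, this answers in every dimension the questions of Forn\ae ss and Sibony \cite{FS01} on the non-wandering set that Ji \cite{Ji} considered on $\PP^2$.

Our last theorem contains \cite[Theorem~C]{Le26}, which gives $|\lambda|>1$ for polarized maps. The Zariski tangent space is denoted by $T_xX$.

\begin{thmC}
Let $g$ be as in Theorem~A. There are $\kappa>1$ and $n_0\geq1$ such that the following holds for every $g$-invariant Borel probability measure $\mu$ and for $\mu$-almost every $x$.
\begin{enumerate}
\item If $v\in T_xX$ and $D_xg^{n_0}(v)\neq0$, then $\lim_n\frac1n\log\|D_xg^n(v)\|\geq\log\kappa$.
\item If $X$ is smooth at $x$ and $x\in\Lambda_Z$, then $D_xg^{n_0}$ has rank $\dim Z$.
\end{enumerate}
In particular, if $g^n(p)=p$, every nonzero eigenvalue of $D_pg^n$ on $T_pX$ has modulus at least $\kappa^n$.
\end{thmC}

\subsection*{The method}
Outside $E$, all inverse branches of all iterates become locally single valued on one finite cover $\eta\colon\tX\to X$. Their derivatives are at most of order $1/\dist(\cdot,E)$. On the other hand, an orbit in $E$ meets the critical set infinitely often, and this produces functions of order one whose pull-backs vanish to high order. Comparing the two facts shows that $E$ is superattracting.

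It follows that $J(g)$ is a compact set disjoint from $E$, and a maximum principle on it shows that no limit of inverse branches agrees with $\eta$ along a curve. This forces all such limits to be constant, and a rescaling makes the convergence exponential. Theorems~B and~C are obtained by repeating this on the components of $E$.

\subsection*{Relation with earlier work}
We owe to Ueda \cite{Ued98} the notion of bounded ramification, the use of open stars, and the normality of inverse branches on local branched covers. For strictly critically finite maps he used a global cover \cite{Ued11}. The passage from a nonconstant limit to a recurrent analytic set in Proposition~\ref{prop:constant} follows his pattern (see also \cite[Section~2]{Ji}). The step from shrinking to exponential shrinking is modelled on the one-dimensional argument of \cite{CJY94}.

For the cores of periodic points in $\PP^N$, superattraction, finiteness and the dimension count of Theorem~C(2) are results of Sun and Zhao \cite{SZ26}. We need them on singular varieties and along nonperiodic orbits, and we prove them differently. The stabilization of jets in Section~\ref{sec:super} is a nonperiodic counterpart of the splitting of the completed local ring in \cite{SZ26,Le26}. Our use of the Artin--Rees lemma comes from Le's multiplier transfer. Lemma~\ref{lem:discrete} takes the place of his exclusion of rotation discs. The proofs of Theorems~A, B and~C use no result of \cite{Le26} or \cite{SZ26}; we quote Le's isospectrality theorem to control the dependence of $\kappa$ on $f$.

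\subsection*{Organization}
After the preliminaries of Section~\ref{sec:prelim}, we build the cover in Section~\ref{sec:branches}. Theorem~A occupies Sections~\ref{sec:super} and~\ref{sec:shrink}, and Theorem~B occupies Section~\ref{sec:cores}. Theorem~C and the Main Theorem are proved in Section~\ref{sec:exponents}. The last three sections give consequences, examples and questions.

\section{Preliminaries}\label{sec:prelim}

Varieties are complex and irreducible, and $(\cO_{X,x},\fm_x)$ is the analytic local ring. The letters $X$, $g$, $B$ always have the meaning they have in Theorem~A. All statements are trivial when $X$ is a point, so we assume $\dim X\geq1$. We scale metrics so that diameters are at most $1$, and put $\dist(x,\emptyset):=1$. Open balls in $X$ are written $\BB(y,r)$, and $\DD$ is the unit disc. A morphism of projective varieties extends locally to the ambient spaces, so it is Lipschitz and its differential is bounded.

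\subsection{Finite maps and open stars}
Let $p\colon X'\to X$ be a finite surjective morphism of normal projective varieties. We use the following standard facts; see \cite{GR84}.
\begin{enumerate}[label=(F\arabic*)]
\item The map $p$ is open. Local degrees multiply under composition, and $\deg_xp=1$ exactly when $p$ is locally biholomorphic at $x$. The sets $\{x:\deg_xp>D\}$ are closed and algebraic. (The local degree is upper semicontinuous, and it is constructible because it is a ratio of orders of stabilizers in a Galois closure.)
\item If $U\subset X$ is open and connected, each component $V$ of $p^{-1}(U)$ is mapped properly onto $U$. The sum of the local degrees over $V\cap p^{-1}(y)$ does not depend on $y\in U$.
\item A connected open subset of a normal variety stays connected when a nowhere dense analytic subset is removed. A continuous map which is holomorphic off such a subset is holomorphic.
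\end{enumerate}
We set $C(g):=\{x:\deg_xg>1\}$.

Fix a finite triangulation of $X$ in which $B$ is a subcomplex \cite{Hir75}. By a simplex we mean an open simplex. The \emph{star} $U_\sigma$ of a simplex $\sigma$ is the union of the simplices whose closure contains $\sigma$; it is open and connected. The set $U_\sigma\setminus B$ is connected, and it is the complement of a subcomplex, so its fundamental group is finitely generated. On manifolds, the next lemma is \cite[Lemma~3.8]{Ued98}.

\begin{lemma}\label{lem:star}
Suppose that $p$ is unramified over $X\setminus B$. If $y\in\sigma$, every component $V$ of $p^{-1}(U_\sigma)$ contains exactly one preimage of $y$.
\end{lemma}

\begin{proof}
For $0<t\leq1$, the homothety $z\mapsto(1-t)y+tz$ maps each simplex of $U_\sigma$ into itself. The images $U_t$ of $U_\sigma$ form a basis of open neighbourhoods of $y$, and the inclusion $U_t\setminus B\subset U_\sigma\setminus B$ is a homotopy equivalence. The covering $V\setminus p^{-1}(B)\to U_\sigma\setminus B$ is connected by (F3), hence so is its restriction over $U_t\setminus B$. By density, $V\cap p^{-1}(U_t)$ is connected for every $t$. Since $p|_V$ is proper, its fibre over $y$ is a single point.
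\end{proof}

\subsection{Orders of vanishing}
A much sharper form of the following lemma is proved in \cite{ABM08}. The form we need has a short proof.

\begin{lemma}\label{lem:chevalley}
Let $\pi\colon Y\to X$ be a surjective morphism, where $Y$ is smooth and projective and $\dim Y=\dim X$. For every $l\geq1$ there is an integer $k(l)$ such that, for all $b\in Y$ and $F\in\cO_{X,\pi(b)}$,
\[
F\circ\pi\in\fm_b^{k(l)}\quad\Longrightarrow\quad F\in\fm_{\pi(b)}^l.
\]
\end{lemma}

\begin{proof}
First fix $b$, and put $x:=\pi(b)$. As $X$ is normal, $\widehat\cO_{X,x}$ is a domain \cite[\S32]{Mat89}. It is finite over $\CC[[t]]$, where $t$ is a system of parameters of $\cO_{X,x}$. So each of its nonzero ideals contains a nonzero element of $\CC[[t]]$. Suppose that $\Phi\in\CC[[t]]$ is nonzero, of least order, with $\Phi(t\circ\pi)=0$. The Jacobian determinant of $t\circ\pi$ is not identically zero, so the chain rule shows that all partial derivatives of $\Phi$ satisfy the same equation. This contradicts minimality. Hence $\widehat\cO_{X,x}\to\widehat\cO_{Y,b}$ is injective, and the preimages of the ideals $\widehat\fm_b^k$ have zero intersection. By Chevalley's lemma \cite[Exercise~8.7]{Mat89}, one of them lies in $\widehat\fm_x^l$.

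For $k\geq l$, let $Y_k$ be the set of points $b$ at which the implication fails with $k$ in place of $k(l)$. In affine charts it suffices to test polynomials $F$ of degree less than $k$, so $Y_k$ is constructible. These sets decrease, and we have shown that their intersection is empty. Their Zariski closures are eventually equal to one set $Y'$, and each $Y_k$ contains a dense open subset of $Y'$. By Baire's theorem, $Y'=\emptyset$.
\end{proof}

\subsection{A substitute for the Green function}
Replacing $H$ by a power, we assume that it is very ample. We use it to embed $X$, and let $\omega$ be the Fubini--Study form.

\begin{lemma}\label{lem:potential}
There are $q>1$ and continuous functions $u_n$ on $X$, converging uniformly to a function $u$, such that every holomorphic map $\phi$ from a plane domain to $X$ satisfies
\begin{equation}\label{eq:potential}
\phi^*\omega\leq q^{-n}(g^n\circ\phi)^*\omega+dd^c(u_n\circ\phi)\qquad(n\geq0).
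\end{equation}
\end{lemma}

\begin{proof}
For $s$ large, $(g^*H)^{\otimes s}\otimes H^{-(s+1)}$ is very ample. Compare its own Fubini--Study metric with the metric induced from $H$. This gives a continuous function $v$ on $X$ with
\[
s\,(g\circ\phi)^*\omega-(s+1)\phi^*\omega+(s+1)\,dd^c(v\circ\phi)\geq0
\]
for all $\phi$. Set $q:=(s+1)/s$ and $u_n:=\sum_{0\leq j<n}q^{-j}v\circ g^j$, and iterate.
\end{proof}

\begin{lemma}\label{lem:lipschitz}
There is $C>0$ with the following property. If $\phi\colon\DD\to X$ is holomorphic and $\|(g^n\circ\phi)'\|\leq1$ on $\DD$ for some $n\geq0$, then $\|\phi'(z)\|\leq C/(1-|z|)$.
\end{lemma}

\begin{proof}
By rescaling, it suffices to treat $z=0$. Suppose that $(\phi_j,n_j)$ satisfy the assumption and $\|\phi_j'(0)\|\to\infty$. By the Brody--Zalcman lemma, after extraction, there are $z_j$ and $r_j\to0$ such that $\psi_j(z):=\phi_j(z_j+r_jz)$ converges to a nonconstant map $\psi\colon\CC\to X$. We may assume that $u_{n_j}$ converges uniformly to a function $u_*$. Since $\|(g^{n_j}\circ\psi_j)'\|\leq r_j$, inequality \eqref{eq:potential} gives $\psi^*\omega\leq dd^c(u_*\circ\psi)$ in the limit. Thus $u_*\circ\psi$ is bounded and subharmonic on $\CC$, hence constant, and $\psi^*\omega=0$. This is a contradiction.
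\end{proof}

\subsection{Invariant subvarieties}
Let $Z\subset X$ be a subvariety with $g(Z)=Z$, and $\nu\colon W\to Z$ its normalization. There is a unique morphism $g_Z\colon W\to W$ with $\nu\circ g_Z=g\circ\nu$. The following is due to Sun and Zhao \cite[Lemma~2.3.2]{SZ26} for $\PP^N$, and to Le \cite[Proposition~2.18]{Le26} for polarized maps.

\begin{proposition}\label{prop:normalization}
The map $g_Z$ is int-amplified and admits a branch boundary.
\end{proposition}

\begin{proof}
The first assertion holds because ampleness is preserved by finite pull-back. For the second, take a triangulation in which $Z$ is also a subcomplex. The function $y\mapsto\#g^{-n}(y)$ is constructible, and it is lower semicontinuous because $g^n$ is open. So the points of $Z$ where it is smaller than its maximum on $Z$ form a proper closed algebraic subset $Z_n\subset Z$. By Lemma~\ref{lem:star}, each $Z_n$ is a union of simplices. Only finitely many sets $Z_n$ can therefore occur, and $Z':=\Sing Z\cup\bigcup_nZ_n$ is a proper closed algebraic subset of $Z$.

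Let $y\in Z\setminus Z'$. By openness of $g^n$, each point of $Z$ near $y$ has exactly one preimage near each point of $g^{-n}(y)$. So $g^n|_Z$ is locally injective over $y$. Since $\nu$ is birational, $g_Z^n$ has local degree one at every point over $\nu^{-1}(y)$. Hence $\nu^{-1}(Z')$ is a branch boundary.
\end{proof}

\section{Ramification and inverse branches}\label{sec:branches}

\subsection{The locus of unbounded ramification}
Set $e_n(y):=\max\{\deg_xg^n:g^n(x)=y\}$ and $e:=\sup_ne_n$, so that $E=\{e=\infty\}$. The sequence $(e_n)$ is nondecreasing, so $E(g^r)=E(g)$ for all $r\geq1$. By Lemma~\ref{lem:star} and (F2), for $y\in\sigma$ the number $e_n(y)$ is the largest degree of $g^n$ on a component of $g^{-n}(U_\sigma)$. Thus $e_n$ and $e$ are constant on simplices. Let $D$ be the largest finite value of $e$.

\begin{proposition}\label{prop:E}
The set $E$ is a closed algebraic subset of $B$, and $g(E)=E$. The orbit of every point of $E$ meets $C(g)$ at infinitely many times.
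\end{proposition}

\begin{proof}
There are finitely many simplices, so $E=\{e_n>D\}$ for $n$ large. This set is closed and algebraic by (F1), and $e=1$ outside $B$. The identity $e(y)=\max_{g(x)=y}e(x)\deg_xg$ gives $g(E)=E$. Hence $g$ permutes the irreducible components of $E$.

Let $y\in E$. Choose $n$ and $x\in g^{-n}(y)$ with $\deg_xg^n>D\deg g$, where $\deg g$ is the topological degree. Let $j$ be least with $\deg_xg^j>D$. Then $g^j(x)\in E$ and $\deg_xg^j\leq D\deg g$, so $g^i(x)\in E\cap C(g)$ for some $j\leq i<n$. Therefore $E=\bigcup_{i\geq1}g^i(E\cap C(g))$.

By Baire's theorem, each component $Z$ of $E$ is $g^i(Z')$ for some $i$ and some subvariety $Z'\subset E\cap C(g)$. A component of $E$ containing $Z'$ is also mapped onto $Z$ by $g^i$, so it equals $Z'$ by dimension. Thus every cycle of components of $E$ has a member contained in $C(g)$.
\end{proof}

Since $E$ is a subcomplex, the stars $U_\sigma$ with $\sigma\not\subset E$ are disjoint from $E$ and cover $X\setminus E$.

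\subsection{One cover for all iterates}
Let $\sigma\not\subset E$. The group $\Gamma_\sigma:=\pi_1(U_\sigma\setminus B)$ acts on the fibre of $g^n$ over its base point, with orbits of size at most $D$. The kernels $K_{\sigma,n}$ of these actions decrease with $n$. They all contain the intersection of the subgroups of index at most $D$, which has finite index because $\Gamma_\sigma$ is finitely generated. So there is $n_*$ such that
\begin{equation}\label{eq:kernels}
K_{\sigma,n_*}\subset K_{\sigma,n}\qquad\text{for all }n\geq0\text{ and all }\sigma\not\subset E.
\end{equation}
Let $\eta\colon\tX\to X$ be the Galois closure of $g^{n_*}$. It is a finite morphism from a normal projective variety, unramified over $X\setminus B$. A \emph{sheet} over $U_\sigma$, for $\sigma\not\subset E$, is a connected component of $\eta^{-1}(U_\sigma)$. A \emph{branch of order $n$} on an open set $O\subset\tX$ is a holomorphic map $h\colon O\to X$ with $g^n\circ h=\eta$.

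\begin{proposition}\label{prop:cover}
Let $S$ be a sheet over $U_\sigma$, and let $n\geq0$.
\begin{enumerate}
\item There are finitely many branches of order $n$ on $S$. Every branch on a connected open subset of $S$ extends uniquely to $S$.
\item If $a\in S$ and $g^n(x)=\eta(a)$, some branch $h$ of order $n$ on $S$ satisfies $h(a)=x$. Its image is the component of $g^{-n}(U_\sigma)$ containing $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
The covering $S^\circ:=S\setminus\eta^{-1}(B)\to U_\sigma\setminus B$ corresponds to $K_{\sigma,n_*}$. By \eqref{eq:kernels}, the covering $g^n$ becomes trivial on $S^\circ$. So there are branches $h_1,\dots,h_s$ on $S^\circ$ whose values at each $a\in S^\circ$ enumerate $g^{-n}(\eta(a))$.

Let $O$ be a small connected neighbourhood of a point $a\in S$. The set $h_i(O\cap S^\circ)$ is connected and close to the finite set $g^{-n}(\eta(a))$. Hence $h_i$ has a limit at $a$, and it extends holomorphically to $S$ by (F3). Any local branch agrees with one $h_i$ near a point of $S^\circ$, which proves~(1).

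For (2), choose $a_j\in S^\circ$ tending to $a$. As $g^n$ is open, there are $x_j\to x$ with $g^n(x_j)=\eta(a_j)$. For some $i$ we have $x_j=h_i(a_j)$ infinitely often, and then $h_i(a)=x$. If $V$ is the component containing $x$, then $h_i$ maps $S^\circ$ onto the connected covering $V\setminus g^{-n}(B)$. The map $h_i\colon S\to V$ is proper, so it is onto.
\end{proof}

In particular, the germs of branches of order $n$ form a covering space of $\eta^{-1}(X\setminus E)$. Fix a resolution of singularities $\rho\colon Y\to\tX$, and set $\pi:=\eta\circ\rho$.

\begin{lemma}\label{lem:pullback}
There is $C_0>0$ such that, if $b,b'\in Y$, $n\geq0$ and $g^n(x)=\pi(b)\notin E$, then
\[
\dist\bigl(x,g^{-n}(\pi(b'))\bigr)\leq C_0\,\frac{\dist(b,b')}{\dist(\pi(b),E)}.
\]
\end{lemma}

\begin{proof}
Affine discs in a finite atlas of $Y$ provide $c>0$ with the following property. If $0<\delta\leq1$ and $\dist(b,b')\leq c\delta$, there is a holomorphic map $\alpha\colon\DD\to Y$ with
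\[
\|(\pi\circ\alpha)'\|\leq\delta/2,\qquad\alpha(0)=b,\qquad\alpha(t)=b'\ \text{ for some }|t|\leq\frac{\dist(b,b')}{2c\delta}.
\]
Take $\delta:=\dist(\pi(b),E)$. If $\dist(b,b')>c\delta$, the inequality holds with $C_0=1/c$. Otherwise, the disc $\pi\circ\alpha$ avoids $E$. Choose a germ of branch at $\rho(b)$ with value $x$, and continue it along $\rho\circ\alpha$. We get $\phi\colon\DD\to X$ with $\phi(0)=x$ and $g^n\circ\phi=\pi\circ\alpha$. As $|t|\leq1/2$, Lemma~\ref{lem:lipschitz} gives $\dist(x,\phi(t))\leq2C|t|$.
\end{proof}

Since $\rho$ is proper and surjective, a family of maps on an open subset of $\tX$ is equicontinuous as soon as its pull-back by $\rho$ is. In particular, bounded families of holomorphic functions are equicontinuous.

\begin{lemma}\label{lem:normal}
Let $S$ be a sheet over $U_\sigma$.
\begin{enumerate}
\item The branches of all orders on $S$ form a normal family.
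\item Let $y\in\sigma$, let $a$ be the unique point of $S$ over $y$, and let $O\subset S$ be a neighbourhood of $a$. There is a neighbourhood $U$ of $y$ such that, for all $n$, every connected subset of $g^{-n}(U)$ lies in $h(O)$ for a branch $h$ of order $n$ on $S$.
\item For each $\varepsilon>0$, one can choose $U$ so that all these connected sets have diameter less than $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lipschitz}, applied to small affine discs, the maps $h\circ\rho$ are locally uniformly Lipschitz on $\rho^{-1}(S)$. So the branches are equicontinuous, and (1) follows from Ascoli's theorem and (F3). The point $a$ is unique by Lemma~\ref{lem:star}. By properness there is a neighbourhood $U\subset U_\sigma$ of $y$ with $S\cap\eta^{-1}(U)\subset O$, and Proposition~\ref{prop:cover}(2) gives~(2). Part (3) follows from (2) and equicontinuity at $a$.
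\end{proof}

\section{Superattraction}\label{sec:super}

Let $A\subset X$ be a nonempty closed algebraic set, with ideal sheaf $\cI_A$. Choose homogeneous polynomials $P_j$ of one degree $s$ which generate $\cI_A$, and set $|\cI_A|([z]):=\max_j|P_j(z)|/\|z\|^s$. By \L ojasiewicz's inequality, there are $C>0$ and an integer $\beta\geq1$ with
\begin{equation}\label{eq:loj}
C^{-1}\dist(\cdot,A)^\beta\leq|\cI_A|\leq C\dist(\cdot,A)\qquad\text{on }X.
\end{equation}

\begin{lemma}\label{lem:criterion}
Assume that $g(A)\subset A$, and that for all $x\in A$ and $l\geq1$ there is $n$ such that $\dist(g^n(z),A)=O(\dist(z,x)^l)$ as $z\to x$. Then $A$ is superattracting.
\end{lemma}

\begin{proof}
We may assume that $A\neq X$. Let $\tau\colon Y'\to X$ be a resolution on which $\cI_A$ becomes the ideal of a divisor $\sum_ia_iD_i$. Let $m_{i,n}$ be the order along $D_i$ of the pull-back of $\cI_A$ by $g^n\circ\tau$. It is nondecreasing in $n$, because $g^*\cI_A\subset\cI_A$. At a very general point $b_i\in D_i$, this pull-back has order exactly $m_{i,n}$ for all $n$. The assumption at $\tau(b_i)$ gives $m_{i,n}\to\infty$.

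For $n$ large we thus have $m_{i,n}\geq2\beta a_i$ for every $i$. By compactness of $Y'$, it follows that $|\cI_A|\circ g^n\leq C'|\cI_A|^{2\beta}$. Now apply \eqref{eq:loj}.
\end{proof}

\begin{proof}[Proof of Theorem~A(1)]
By Proposition~\ref{prop:E}, it remains to verify the assumption of Lemma~\ref{lem:criterion} for $E$. Let $k:=k(2)$ be given by Lemma~\ref{lem:chevalley} for $\pi$. Fix $x\in E$ and $l\geq1$, and write $x_n:=g^n(x)$.

\emph{Step 1: a function of order one whose pull-back has order at least $l$.} Let $V_n$ be the image of $(g^n)^*\colon\cO_{X,x_n}\to\cO_{X,x}/\fm_x^l$. These finite-dimensional spaces decrease. By Proposition~\ref{prop:E}, we can choose $n$ with $V_{n+1}=V_n$ and $x_n\in C(g)$.

The map $g$ is not injective near $x_n$, so $g^*\colon\fm_{x_{n+1}}\to\fm_{x_n}/\fm_{x_n}^2$ is not onto. Pick $F_0\in\fm_{x_n}$ whose class is outside the image. As $V_{n+1}=V_n$, there is $F_1\in\fm_{x_{n+1}}$ with $F_0\circ g^n\equiv F_1\circ g^{n+1}$ modulo $\fm_x^l$. The function $F:=F_0-F_1\circ g$ satisfies
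\[
F\notin\fm_{x_n}^2\qquad\text{and}\qquad F\circ g^n\in\fm_x^l.
\]

\emph{Step 2: a lower bound.} The function $F\circ\pi$ has order less than $k$ at every point of the compact set $\pi^{-1}(x_n)$. So, at each point near this set, one of its derivatives of order less than $k$ is bounded away from zero. By the Cauchy estimates there is $c>0$ such that
\begin{equation}\label{eq:lower}
\sup\{|F(\pi(b'))|:\dist(b',b)\leq s\}\geq cs^k
\end{equation}
for all $b$ near $\pi^{-1}(x_n)$ and all small $s>0$.

\emph{Step 3: an upper bound.} Let $z$ be close to $x$, and set $t:=\dist(z,x)$ and $\delta:=\dist(g^n(z),E)$. We may assume that $\delta>0$. Choose $b\in\pi^{-1}(g^n(z))$; it is close to $\pi^{-1}(x_n)$. If $\dist(b',b)\leq t\delta$, Lemma~\ref{lem:pullback} gives a point $z'$ with $g^n(z')=\pi(b')$ and $\dist(z',z)\leq C_0t$. Hence
\[
|F(\pi(b'))|=|F\circ g^n(z')|=O(t^l).
\]
With \eqref{eq:lower} we obtain $(t\delta)^k=O(t^l)$, that is, $\delta=O(t^{l/k-1})$. Since $k$ is fixed and $l$ is arbitrary, Lemma~\ref{lem:criterion} applies.
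\end{proof}

\section{Exponential shrinking}\label{sec:shrink}

The set $J:=X\setminus\Bas(E)$ is now compact, totally invariant and disjoint from $E$. Orbits converge to $E$ locally uniformly on the basin. Therefore
\begin{equation}\label{eq:accumulate}
\text{if $K\subset X\setminus E$ is compact, the sets $g^{-n}(K)$ accumulate only on $J$.}
\end{equation}
In particular $J\neq\emptyset$.

\subsection{Limits of branches}
A \emph{limit branch} on a sheet $S$ is a locally uniform limit of branches on $S$ whose orders tend to infinity. By Lemma~\ref{lem:normal}(1), the limit branches on $S$ form a compact family. By \eqref{eq:accumulate}, they take values in $J$.

\begin{lemma}\label{lem:discrete}
If $h$ is a limit branch on a sheet, the analytic set $\{h=\eta\}$ is discrete.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\tX$ be the set of points $a$ which are non-isolated points of $\{h=\eta\}$ for some limit branch $h$ on some sheet containing $a$. Any sheet containing $a$ may be used here: extend the approximating branches to it by Proposition~\ref{prop:cover}(1), and extract a limit. The set $\Sigma$ lies in the compact set $\eta^{-1}(J)$, which is covered by sheets.

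We claim that $\Sigma$ is closed. Let $a_j\in\Sigma$ tend to $a$. Choose the corresponding limit branches $h_j$ on one sheet $S\ni a$, and assume that they converge to a limit branch $h$. Identify a neighbourhood of $a$ in $S$ with a closed analytic subset of a Euclidean ball centred at $a$. In this ball, $\{h_j=\eta\}$ has an irreducible component of positive dimension through $a_j$. It is connected, closed and not compact, so it meets any given smaller sphere about $a$ once $j$ is large. Hence $\{h=\eta\}$ meets every such sphere, and $a\in\Sigma$.

Suppose that $\Sigma\neq\emptyset$. Let $u$ be the function of Lemma~\ref{lem:potential}, and choose $a\in\Sigma$ at which $u\circ\eta|_\Sigma$ is maximal. There are a limit branch $h$ and a nonconstant holomorphic map $\phi\colon\DD\to\{h=\eta\}$ with $\phi(0)=a$. Then $\phi(\DD)\subset\Sigma$. Put $\psi:=\eta\circ\phi=h\circ\phi$, and write $h=\lim h'_j$ with $h'_j$ a branch of order $n_j\to\infty$. Applied to $h'_j\circ\phi$, inequality \eqref{eq:potential} reads
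\[
(h'_j\circ\phi)^*\omega\leq q^{-n_j}\psi^*\omega+dd^c(u_{n_j}\circ h'_j\circ\phi).
\]
In the limit, $\psi^*\omega\leq dd^c(u\circ\psi)$. So $u\circ\psi$ is subharmonic. It is maximal at $0$, hence constant, and $\psi^*\omega=0$. But $\psi$ is not constant, because $\eta$ is finite. Thus $\Sigma=\emptyset$.
\end{proof}

\begin{proposition}\label{prop:constant}
Every limit branch is constant.
\end{proposition}

\begin{proof}
Suppose that branches $h_j$ of orders $n_j\to\infty$ converge on a sheet $S$ to a nonconstant map $h$.

\emph{Step 1: a single chain of branches.} There are finitely many branches of each order on $S$. After a diagonal extraction, for each $i$ the map $g^{n_j-i}\circ h_j$ is a fixed branch $\varphi_i$ of order $i$ for all large $j$. Then $g\circ\varphi_{i+1}=\varphi_i$. Choose integers $i_l$ with $m_l:=i_{l+1}-i_l\to\infty$ such that $\varphi_{i_l}$ converges to a limit branch $\varphi$.

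The map $\varphi$ is not constant. Otherwise, let $y\in J$ be its value. Given $\varepsilon>0$, take $U\ni y$ as in Lemma~\ref{lem:normal}(3). If $Q\subset S$ is compact and connected, then $\varphi_i(Q)\subset U$ for some $i$. For large $j$, the connected set $h_j(Q)$ lies in $g^{-(n_j-i)}(U)$, so its diameter is less than $\varepsilon$. This would make $h$ constant.

\emph{Step 2: recurrence.} Choose a compact connected set $Q\subset S$ with nonempty interior such that $\varphi(Q)\subset U_{\sigma'}$ for some $\sigma'\not\subset E$. The set $\varphi(Q)$ is uncountable. Let $S'$ be a sheet over $U_{\sigma'}$. For large $l$ we have
\[
g^{m_l}(\varphi_{i_{l+1}}(Q))=\varphi_{i_l}(Q)\subset U_{\sigma'}.
\]
By Proposition~\ref{prop:cover}(2), $\varphi_{i_{l+1}}(Q)\subset p_l(S')$ for a branch $p_l$ of order $m_l$ on $S'$. Along a subsequence, $p_l$ converges to a limit branch $p$.

Let $z\in Q$, and choose $a_l\in S'$ with $p_l(a_l)=\varphi_{i_{l+1}}(z)$. Then $\eta(a_l)=\varphi_{i_l}(z)$ tends to $\varphi(z)\in U_{\sigma'}$. As $\eta\colon S'\to U_{\sigma'}$ is proper, a further subsequence of $(a_l)$ converges to some $a\in S'$, and $p(a)=\varphi(z)=\eta(a)$. Thus $\eta(\{p=\eta\})$ contains the uncountable set $\varphi(Q)$, contrary to Lemma~\ref{lem:discrete}.
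\end{proof}

\subsection{End of the proof of Theorem~A}

\begin{proof}[Proof of Theorem~A(2)]
Apply Lemma~\ref{lem:normal}(2) with $O$ relatively compact in $S$. By Proposition~\ref{prop:constant}, every $y\notin E$ has an open neighbourhood $U_y$, relatively compact in $X\setminus E$, such that the largest diameter of a component of $g^{-n}(U_y)$ tends to zero. Define
\[
M_n(r):=\sup\{\diam A:\ A\text{ connected},\ g^n(A)\subset\BB(y,r)\text{ for some }y\in J\}.
\]
By compactness of $J$, there is $0<r_0<\dist(J,E)$ with $M_n(r_0)\to0$.

We claim that, for some $r_1>0$,
\begin{equation}\label{eq:half}
M_n(r_1)\leq\tfrac12M_n(r_0)\qquad\text{for all large }n.
\end{equation}
Let $y\in J$, and let $S$ and $a$ be as in Lemma~\ref{lem:normal}(2). Choose a connected open set $O\ni a$ in $S$ with $\eta(O)\subset\BB(y,r_0)$. Every branch $h$ of order $n$ satisfies $\diam h(O)\leq M_n(r_0)$. Once $M_n(r_0)$ is small, we can read $h|_O$ in a unitary affine chart centred at $h(a)$, where distances are distorted by a bounded factor. The maps $h/M_n(r_0)$ then form a bounded family of holomorphic maps on $O$, which is equicontinuous at $a$. So there is a neighbourhood $O'$ of $a$, independent of $n$ and $h$, with $\diam h(O')\leq M_n(r_0)/2$. Lemma~\ref{lem:normal}(2) attaches to $O'$ a neighbourhood of $y$. These neighbourhoods cover $J$, and a Lebesgue number gives \eqref{eq:half}.

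By \eqref{eq:accumulate} and since $M_n(r_0)\to0$, there is $n_1$ such that every connected subset of $g^{-n_1}(\BB(y,r_0))$, $y\in J$, lies in a ball of radius $r_1$ centred on $J$. Hence, for large $n$,
\[
M_{n+n_1}(r_0)\leq M_n(r_1)\leq\tfrac12M_n(r_0).
\]
Thus $M_n(r_0)=O(\kappa_0^{-n})$ with $\kappa_0:=2^{1/n_1}$. Finally, let $y\notin E$. For the same reasons, there is $n_2$ such that every component of $g^{-n_2}(U_y)$ lies in a ball of radius $r_0$ centred on $J$. The components of $g^{-n-n_2}(U_y)$ then have diameter at most $M_n(r_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~A(3)]
Let $y\notin E$. Since $X\setminus E$ is connected, we can cover $J\cup\{y\}$ by finitely many connected open sets as in~(2), with connected union. For $x\in J$, join $g^n(x)$ to $y$ by a chain of distinct sets of this cover. By (F2), this chain lifts to a chain of components of their preimages, starting at $x$. So $\dist(x,g^{-n}(y))=O(\kappa_0^{-n})$ uniformly in $x\in J$. With \eqref{eq:accumulate}, this proves the Hausdorff convergence.

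Periodic points outside $E$ belong to $J$. Conversely, let $x\in J$, and let $V_0$ be a small connected neighbourhood of $x$ as in~(2). Taking $y=x$ above, we find $n\geq1$ and a component $V_1$ of $g^{-n}(V_0)$ contained in $V_0$. Inductively, since $g^n(V_j)=V_{j-1}\supset V_j$, some component $V_{j+1}$ of $g^{-n}(V_j)$ is contained in $V_j$. By~(2), $\bigcap_j\overline{V_j}$ is a single point, and it is fixed by $g^n$.

On $\PP^N$, the equilibrium measure is invariant, gives no mass to proper algebraic sets, and has totally invariant support \cite{DS10}. By Poincar\'e recurrence it gives no mass to $\Bas(E)$, so its support lies in $J$. The Hausdorff convergence, for $y$ in the support, gives the other inclusion.
\end{proof}

\section{Cores: proof of Theorem~B}\label{sec:cores}

Let $Z$ be a subvariety with $g(Z)=Z$, and $\nu\colon W\to Z$ its normalization. For $w\in W$, we write $w_n:=g_Z^n(w)$. Let $\fp_w$ and $R_w$ be the kernel and the image of $\nu^*\colon\cO_{X,\nu(w)}\to\cO_{W,w}$, and let $\fn_w$ be the maximal ideal of $R_w$. Thus $R_w$ is the local ring of the local irreducible component of $Z$ determined by $w$. The ring $\cO_{W,w}$ is a finite $R_w$-module, and $\fn_w\cO_{W,w}$ contains a power of $\fm_w$. By the Artin--Rees lemma, for all $w$ and $l$ there is $l'$ with
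\begin{equation}\label{eq:AR}
R_w\cap\fm_w^{l'}\subset\fn_w^l.
\end{equation}

\begin{lemma}\label{lem:absorb}
Suppose that $Z$ is an irreducible component of a superattracting set $A$. For every $l$ there is $n$ such that
\[
(g^n)^*\fp_{w_n}\subset\fm_{\nu(w)}^l\qquad\text{for all }w\in W.
\]
In particular, $Z$ is superattracting.
\end{lemma}

\begin{proof}
Let $k:=k(l)$ be given by Lemma~\ref{lem:chevalley} for $\pi$. Iterating the definition, we find $n$ with $\dist(g^n(z),A)\leq C\dist(z,A)^k$ on $X$.

Let $F\in\fp_{w_n}$. There are points $w'$ arbitrarily close to $w$ such that $\nu(w'_n)$ is a smooth point of $A$. Near such a point, $A$ is the image of a neighbourhood of $w'_n$, so $F$ vanishes on $A$ there. For $z$ near $\nu(w')$ we get
\[
|F(g^n(z))|=O\bigl(\dist(g^n(z),A)\bigr)=O\bigl(\dist(z,\nu(w'))^k\bigr).
\]
So $F\circ g^n\circ\pi$ has order at least $k$ at the points of $\pi^{-1}(\nu(w'))$. This is a closed condition and $\pi$ is proper, so it also holds at some point of $\pi^{-1}(\nu(w))$. Hence $F\circ g^n\in\fm^l_{\nu(w)}$.

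The ideal $\fp_{w_n}$ contains the stalk of $\cI_Z$. The last assertion thus follows from \eqref{eq:loj} and Lemma~\ref{lem:criterion}.
\end{proof}

\begin{lemma}\label{lem:transitive}
If $Z$ is superattracting for $g$, and a subvariety $Z'\subset W$ is superattracting for $g_Z$, then $\nu(Z')$ is superattracting for $g$.
\end{lemma}

\begin{proof}
Let $w\in Z'$ and $l\geq1$. Take $n$ as in Lemma~\ref{lem:absorb}, and then $l'$ as in \eqref{eq:AR} at the point $w_n$. Lemma~\ref{lem:absorb}, applied to $g_Z$ and $Z'$, gives $n'$ such that $g_Z^{n'}$ pulls $\cI_{Z'}$ back into $\fm_{w_n}^{l'}$.

Let $F$ be a germ at $\nu(w_{n+n'})$ which vanishes on $\nu(Z')$. Then
\[
\nu^*(F\circ g^{n'})=(F\circ\nu)\circ g_Z^{n'}\in R_{w_n}\cap\fm_{w_n}^{l'}\subset\fn_{w_n}^l.
\]
So $F\circ g^{n'}\in\fp_{w_n}+\fm_{\nu(w_n)}^l$, and $F\circ g^{n+n'}\in\fm_{\nu(w)}^l$. We conclude by \eqref{eq:loj} and Lemma~\ref{lem:criterion}.
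\end{proof}

\begin{proof}[Proof of Theorem~B]
If $Z$ is a core, call \emph{children} of $Z$ the images under $\nu$ of the irreducible components of $E(g_Z)$. They are cores, by Theorem~A(1) and Lemmas~\ref{lem:absorb} and~\ref{lem:transitive} applied to an iterate. Let $\cZ$ be the smallest family which contains $X$ and the children of its members. It is finite, because children have smaller dimension. Below, basins refer to an iterate $G$ which preserves all the cores under discussion. By the definition of $J(g_Z)$, and because basins are open,
\begin{equation}\label{eq:children}
Z\setminus\Lambda_Z\subset\bigcup_{Z'\text{ child of }Z}\Bas(Z').
\end{equation}

\emph{Disjointness.} Let $Z,Z'$ be cores, and suppose that $\nu(w)\in Z'$ for some $w\in J(g_Z)$. Let $y\in W\setminus E(g_Z)$. By Theorem~A(3), there are $y^{(n)}\in g_Z^{-n}(y)$ tending to $w$. As $G^n$ converges to $Z'$ uniformly near $\nu(w)$, the point $\nu(y)=G^n(\nu(y^{(n)}))$ lies in $Z'$. Hence $Z\subset Z'$. By symmetry, $\Lambda_Z\cap\Lambda_{Z'}\neq\emptyset$ implies $Z=Z'$.

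\emph{Limit sets.} Given $x\in X$, choose $Z\in\cZ$ of least dimension with $x\in\Bas(Z)$. The limit set of $x$ under $G$ lies in $Z$ and misses the open basins of the children of $Z$. By \eqref{eq:children}, it lies in $\Lambda_Z$. Taking $x\in\Lambda_{Z'}$ for an arbitrary core $Z'$, we see by disjointness that $Z'\in\cZ$.

\emph{The non-wandering set.} A non-wandering point $x$ of $g$ is chain recurrent for $g$, hence for every iterate of $g$. If $Z$ is a core, one iterate maps every small $\varepsilon$-neighbourhood of $Z$ into the $\varepsilon/2$-neighbourhood. So $x\notin\Bas(Z)\setminus Z$. Choosing a core $Z\ni x$ of least dimension, we get $x\in\Lambda_Z$ from \eqref{eq:children}. Conversely, periodic points are dense in each $\Lambda_Z$ by Theorem~A(3).
\end{proof}

\section{Lyapunov exponents: Theorem~C and the Main Theorem}\label{sec:exponents}

\subsection{Expansion along a core}
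Let $Z$ be a core of positive dimension with $g(Z)=Z$. We keep the notation of Section~\ref{sec:cores}, and let $\kappa_Z$ be the constant of Theorem~A(2) for $g_Z$.

Let $T_w\subset T_{\nu(w)}X$ be the annihilator of $\fp_w$; it is the dual of $\fn_w/\fn_w^2$. The injective map $g_Z^*\colon\cO_{W,w_1}\to\cO_{W,w}$ sends $R_{w_1}$ into $R_w$, and $Dg(T_w)\subset T_{w_1}$. We say that $w$ is \emph{good} if $\deg_wg_Z=1$ and $g_Z^*R_{w_1}=R_w$. In that case $Dg\colon T_w\to T_{w_1}$ is an isomorphism.

A morphism of analytic algebras is onto exactly when it is onto on cotangent spaces. So the second condition says that $Dg|_{T_w}$ is injective. By \eqref{eq:AR}, $T_w$ is the union over $l$ of the annihilators of $(\nu^*)^{-1}(\fm_w^l)$. Hence $\{(w,v):v\in T_w\}$ is a countable union of constructible sets. It follows that the set of good points is Borel, and so is the least constant $C(y)$ in Lemma~\ref{lem:cauchy} below.

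\begin{lemma}\label{lem:good}
Every $g_Z$-invariant probability measure on $J(g_Z)$ gives full mass to the good points.
\end{lemma}

\begin{proof}
By Poincar\'e recurrence in the natural extension, it suffices to show that a backward orbit $(w_{-n})_{n\geq0}$ in $J(g_Z)$ consists of good points for $n$ large. Since $w_0\notin E(g_Z)$, there is $n_1$ such that $\deg_{w_{-n}}g_Z=1$ for $n>n_1$. Use $g_Z^*$ to identify the rings $\cO_{W,w_{-n}}$, $n\geq n_1$. The rings $R_{w_{-n}}$ become an increasing sequence of submodules of a finite module over the Noetherian ring $R_{w_{-n_1}}$. This sequence is stationary.
\end{proof}

\begin{lemma}\label{lem:cauchy}
For every $y\in J(g_Z)$ there is $C(y)<\infty$ such that, if $w_n=y$ and $w_0,\dots,w_{n-1}$ are good, then
\[
\|v\|\leq C(y)\,\kappa_Z^{-n}\,\|Dg^n(v)\|\qquad(v\in T_w).
\]
\end{lemma}

\begin{proof}
Triangulate $W$ as in Section~\ref{sec:prelim}. Let $U$ be a connected neighbourhood of $y$ as in Theorem~A(2), contained in the star of the simplex of $y$.

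If $F\in\cO(U)$ has its germ at $y$ in $\fn_y$, let $dF\in T_y^*$ be its class in $\fn_y/\fn_y^2$. We claim that
\begin{equation}\label{eq:cauchy}
\|dF\|\leq C_1\sup_U|F|,
\end{equation}
with $C_1$ independent of $F$. Pull $F$ back to a resolution of $W$, and fix a point over $y$. By Lemma~\ref{lem:chevalley} and \eqref{eq:AR}, $dF$ vanishes whenever the jet of a certain fixed order vanishes at this point. So $dF$ is a linear function of that jet, and the Cauchy estimates give \eqref{eq:cauchy}.

Each $n$ involves finitely many points $w$, so we may assume that $n$ is large. As $\deg_wg_Z^n=1$, Lemma~\ref{lem:star} and (F2) give a holomorphic inverse $h\colon U\to W$ of $g_Z^n$ with $h(y)=w$. The set $\nu(h(U))$ has diameter $O(\kappa_Z^{-n})$. In a unitary affine chart centred at $\nu(w)$, choose a linear function $\ell$ of norm one with $d\ell(v)=\|v\|$. Put $F:=\ell\circ\nu\circ h$, so that $\sup_U|F|=O(\kappa_Z^{-n})$.

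We have $(g_Z^n)^*F=\nu^*\ell\in\fn_w$. Since the orbit is good, the germ of $F$ lies in $\fn_y$, and $dF(Dg^n(v))=d\ell(v)=\|v\|$. Now apply \eqref{eq:cauchy}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~C]
Extend $D_xg$ by zero on the orthogonal complement of $T_xX$ in the tangent space of the ambient projective space. This gives a bounded measurable cocycle. By Oseledets' theorem \cite{Rue79}, for $\mu$-almost every $x$ the limit in~(1) exists in $[-\infty,\infty)$ for all $v\in T_xX$.

We may replace $g$ by an iterate which preserves every core. By Theorem~B, $\mu$ is carried by the disjoint invariant sets $\Lambda_Z$, so we may assume that it is carried by one of them. Lemma~\ref{lem:absorb} with $l=2$ gives $n_0$, the same for all cores, such that
\begin{equation}\label{eq:into}
Dg^{n_0}(T_{\nu(w)}X)\subset T_{w_{n_0}}\qquad(w\in W).
\end{equation}
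If $Z$ is a point, the right side is zero and there is nothing more to prove. Assume that $\dim Z\geq1$, and let $\kappa$ be the least of the constants $\kappa_Z$ over such cores.

(1) Lift $\mu$ to a probability measure on $J(g_Z)$, and take a limit of Ces\`aro averages of its images. We get a $g_Z$-invariant measure $\hat\mu$ with $\nu_*\hat\mu=\mu$. For $\hat\mu$-almost every $w$, all the points $w_n$ are good by Lemma~\ref{lem:good}, and $\liminf_nC(w_n)<\infty$ by recurrence.

Fix such a point $w$, and let $x:=\nu(w)$ and $v\in T_xX$. By \eqref{eq:into} and Lemma~\ref{lem:cauchy},
\[
\|D_xg^{n_0}(v)\|\leq C(w_n)\,\kappa^{-(n-n_0)}\,\|D_xg^n(v)\|\qquad(n\geq n_0).
\]
Letting $n\to\infty$ along a sequence on which $C(w_n)$ is bounded, we obtain~(1).

(2) For the same $w$, the image of $D_xg^{n_0}$ is $T_{w_{n_0}}$, so the rank is $t:=\dim T_w\geq\dim Z$. Given $l\geq2$, take $n$ as in Lemma~\ref{lem:absorb}. Then $(g^n)^*$ induces a homomorphism $R_{w_n}/\fn_{w_n}^l\to\cO_{X,x}/\fm_x^l$. It is injective on cotangent spaces, because $R_{w_n}\to R_w$ is an isomorphism. If $X$ is smooth at $x$, its image thus contains all monomials of degree less than $l$ in $t$ coordinates. Hence
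\[
\binom{t+l-1}{t}\leq\dim_\CC R_{w_n}/\fn_{w_n}^l=\dim_\CC R_w/\fn_w^l=O(l^{\dim Z}),
\]
and $t=\dim Z$.

Finally, let $g^n(p)=p$, and apply (1) to the uniform measure on the orbit of $p$. An eigenvector of $D_pg^n$ with eigenvalue $\lambda\neq0$ is killed by no iterate, and its exponent is $\frac1n\log|\lambda|$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Theorem~C gives (2), and it gives (1) with a constant $\kappa(f)$. To make this constant uniform we use \cite[Proposition~8.3(2)]{Le26}. It states that, in a holomorphic family of PCF endomorphisms of $\PP^N$ of degree $d$ over a connected manifold, the multiset of characteristic polynomials of $Df^n$ at the fixed points of $f^n$ is constant, for every $n$.

Fix $\delta\geq1$. Let $\mathcal P$ be the set of endomorphisms $f$ of degree $d$ for which there is a nonzero form $Q$ of degree $\delta$ with
\[
f\bigl(C(f)\cup\{Q=0\}\bigr)\subset\{Q=0\}.
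\]
Its members are PCF, since $\PC(f)$ is then a union of components of $\{Q=0\}$. It contains every PCF map of degree $d$ with $\deg\PC(f)=\delta$. By Chevalley's constructibility theorem, $\mathcal P$ is constructible, hence a finite union of smooth irreducible locally closed subvarieties. These are connected manifolds, so the multipliers are constant on each of them. Choose one map $f_i$ in each, and take $\kappa:=\min_i\kappa(f_i)$.
\end{proof}

\section{Consequences}

\begin{corollary}\label{cor:height}
Let $f$ and $\kappa$ be as in the Main Theorem, and let $\lambda\neq0$ be a multiplier of a cycle of period $n$. Every conjugate of $\lambda$ over $\QQ$ has modulus at least $\kappa^n$, so the absolute logarithmic height of $\lambda$ is at least $n\log\kappa$. For each $R$, only finitely many cycles have a nonzero multiplier whose modulus or height is at most $R$.
\end{corollary}

\begin{proof}
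An automorphism $\gamma$ of $\CC$ transforms $f$ into a PCF map with the same values of $N$, $d$ and $\deg\PC(f)$. Hence $|\gamma(\lambda)|\geq\kappa^n$ for all $\gamma$. As in \cite[Corollary~8.1]{Le26}, this forces $\lambda$ to be algebraic. The archimedean places alone give the height bound. The last assertion holds because there are finitely many cycles of each period.
\end{proof}

For $N=2$, the next statement is \cite[Theorem~1.6]{Ji}.

\begin{corollary}
Let $f$ be a PCF endomorphism of $\PP^N$ of degree at least two, and let $K$ be a compact set with $f(K)\subset K$. Then $f$ is uniformly expanding on $K$ if and only if $K\cap C(f)=\emptyset$.
\end{corollary}

\begin{proof}
The condition is clearly necessary. If it holds, then $K\cap E=\emptyset$ by Proposition~\ref{prop:E}, so $K\subset J$. By Lemma~\ref{lem:normal}(3) and compactness, there is $r\leq r_0$ such that $M_n(r)<\dist(K,C(f))$ for all $n$, in the notation of Section~\ref{sec:shrink}. For $x\in K$, the component of $f^{-n}(\BB(f^n(x),r))$ containing $x$ is therefore an unramified covering of a ball. The corresponding inverse of $f^n$ has image of diameter $O(\kappa_0^{-n})$. By the Cauchy estimates, $\|(D_xf^n)^{-1}\|=O(\kappa_0^{-n})$ uniformly on $K$.
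\end{proof}

\section{Examples}

\begin{example}\label{ex:degree}
The constant $\kappa$ cannot depend on $N$ and $d$ alone. Parameters $c$ for which $z^2+c$ is PCF accumulate at every boundary point of the Mandelbrot set, in particular at $1/4$. For such $c$, the map $(z_1^2+c,z_2^2,\dots,z_N^2)$ extends to a PCF endomorphism of $\PP^N$ of degree two. It has a fixed point with the multiplier $1+\sqrt{1-4c}$, which tends to $1$ as $c\to1/4$.
\end{example}

\begin{example}\label{ex:amplified}
The product of two PCF rational maps of different degrees, both at least two, satisfies our assumptions on $\PP^1\times\PP^1$ and is not polarized.

Among isogenies $g$ of an abelian variety, where one can take $B=\emptyset$, our assumption is also necessary. Indeed, if the conclusion of Theorem~C holds, all eigenvalues of $D_0g$ have modulus greater than one. Comparing Hermitian forms, we see that $(g^n)^*H\otimes H^{-1}$ is ample for $H$ ample and $n$ large. The line bundle $\bigotimes_{0\leq j<n}(g^j)^*H$ then shows that $g$ is int-amplified.
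\end{example}

\section{Questions}

\begin{question}
Our argument uses compactness and gives no value for $\kappa$. Is there an explicit lower bound for $\kappa-1$ in terms of $N$, $d$ and $\deg\PC(f)$? Can $\chi$ be chosen to depend only on these numbers?
\end{question}

\begin{question}
Let $T$ be the Green current of a PCF endomorphism of $\PP^N$. Is the complement of the support of $T^k$ the union of the basins of the cores of dimension less than $k$? The answer is yes for $k=1$ by \cite[Theorem~A]{SZ26}, and for $k=N$ by Theorems~A and~B.
\end{question}

\end{document}
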